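\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Fact}[Prop]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Ex}[Prop]{Example}
\newtheorem{Rem}[Prop]{Remark}

\def\C{{\mathbb C}} \def\R{{\mathbb R}} \def\PP{{\mathbb P}} \def\G{{\mathbb G}}
\def\cO{{\mathcal O}} \def\e{\varepsilon} \def\vf{{\mathbf f}}
\def\poly{\operatorname{poly}} \def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}} \def\dist{\operatorname{dist}}

\begin{document}

\title{B\'ezout bounds for Noetherian functions at singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi_1,\dots,\varphi_n$ be holomorphic solutions of arbitrary algebraic ordinary differential equations. We prove that the number of isolated solutions, in a fixed compact set, of a system of degree $d$ in $x_i,\varphi_i(x_i)$ is bounded by a polynomial in $d$. The set may contain singular points of the differential equations, regular or irregular. Neither Nesterenko's $D$-property nor any arithmetic condition is assumed, and the bound depends only on the behavior of the functions near the boundary of the domain.

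Polynomial bounds persist under composition and under solving Noetherian systems with logarithmic poles along arbitrary divisors. As applications we obtain, for the resulting class, a {\L}ojasiewicz inequality with polynomial exponent and a polylogarithmic bound for rational points.
\end{abstract}
\maketitle

\section{Introduction}

The number of isolated solutions of a polynomial system is bounded by a power of its degree. This fails as soon as a single holomorphic function is allowed in the equations: the graph of a lacunary series can meet algebraic curves in a number of points that grows arbitrarily fast with their degree (see \cite{BNZ}). In several variables, even a growth bound on the functions does not control their isolated common zeros \cite{CS}.

Khovanskii showed that differential equations can restore the algebraic behavior. He proved this for the Pfaffian functions \cite{Kh} and conjectured a local version for the much larger class of \emph{Noetherian functions}, the solutions of nonsingular polynomial differential systems. Binyamini and Novikov \cite{BN15} obtained the first general bounds for degenerating Noetherian intersections. They left aside the singular points of the differential system, and the later theory of \cite{B24} admits logarithmic poles only. Holomorphic solutions at worse singularities arise naturally:
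\begin{itemize}
\item Cauchy integrals $\int_\gamma\rho(s)(1+xs)^{-1}ds$ over compact paths, where $\rho$ is an exponential, Airy or Bessel function.
\item Analytic invariant curves through degenerate singular points of polynomial vector fields, such as convergent center manifolds.
\item Families in which singular points merge, so that the local data at these points are unbounded even if each of them is logarithmic.
\end{itemize}

In this paper we prove a B\'ezout theorem, polynomial in the degree, for all holomorphic solutions of algebraic ordinary differential equations and for the functions of several variables built from them. The proof never examines the singular points. We show that polynomial B\'ezout bounds extend across compact sets, as holomorphic functions do in Hartogs' theorem, and that they survive Noetherian extensions of an \emph{arbitrary} ring satisfying them. The result follows by alternating these two principles.

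\subsection{Singular Noetherian functions}

Let $U\subset\C^n$ be a domain. A \emph{ring on $U$} is a ring $S$ with $\C[x]\subset S\subset\cO(U)$. It is \emph{differential} if it is closed under all $\partial/\partial x_i$. Given a finite tuple $\vf$ in $S$, a \emph{function of degree $d$} is a function $P(x,\vf(x))$ with $\deg P\le d$. A holomorphic function $\varphi$ of one variable is \emph{differentially algebraic} if $P(x,\varphi,\dots,\varphi^{(k)})=0$ for some nonzero polynomial $P$.

\begin{Def}\label{def:class}
A differential ring on $U$ is \emph{singular Noetherian} if it is obtained from $\C[x]$ in finitely many steps, each of which replaces a ring $S$ by the differential ring generated by $S$ and one of the following.
\begin{enumerate}
\item[(N)] The components of a holomorphic map $g:U\to\C^m$ satisfying
\begin{equation}\label{eq:log}
 dg=\sum_{i=1}^r F_i(x,g)\,\frac{dq_i}{q_i},\qquad F_i\in S[y_1,\dots,y_m]^m,\quad q_i\in S\setminus\{0\}.
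\end{equation}
\item[(C)] A function $\varphi\circ h$, where $h\in S$ and $\varphi$ is holomorphic and differentially algebraic on a domain containing $h(U)$.
\end{enumerate}
\end{Def}

One step (N) with $q_i=x_i$ already gives all Noetherian functions, and the log-Noetherian functions of \cite{B24} on a polydisc. Step (C) goes beyond these.

\begin{Ex}
The function $\varphi(x)=\int_0^1e^{-s}(1+xs)^{-1}ds$ is holomorphic for $|x|<1$ and satisfies
\[
 x^2\varphi'+(x+1)\varphi=1-\frac1{e(1+x)}.
\]
It is not log-Noetherian at $0$. Indeed, let $E$ be the field generated over $\C(x)$ by a log-Noetherian chain. After extending scalars to meromorphic germs, the differentials of the chain generate a lattice in $\Omega_{E/\C(x)}$ stable under $x\partial_x$. This differential module and its submodules are therefore regular singular. But $\varphi$ is transcendental, having a logarithmic singularity at $-1$, and its differential satisfies the irregular equation $x^2\xi'+(x+1)\xi=0$.
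\end{Ex}

\subsection{Historical sketch}

For $n=1$, polynomial multiplicity estimates at a nonsingular point are due to Nesterenko \cite{N88} and Gabrielov \cite{G99}. At a singular point Nesterenko \cite{N96} proved such estimates under a hypothesis on the invariant ideals, the $D$-property; see also \cite{B14}. For the number of zeros in a compact set, Novikov and Yakovenko \cite{NY} gave an explicit bound that is not polynomial in the degree. Polynomial bounds were obtained by Binyamini \cite{B19a} under a condition on orbit closures, and essentially optimal ones by Binyamini and Salant \cite{BS} under a global $D$-property.

For $n>1$ the main difficulty comes from systems close to one with non-isolated solutions. Gabrielov \cite{G95} overcame it locally in the complex Pfaffian case. Gabrielov and Khovanskii \cite{GK} bounded the multiplicity of an isolated Noetherian intersection. Binyamini and Novikov \cite{BN15} bounded the number of solutions born from a non-isolated one, at a nonsingular point, when the deformation is Noetherian in its parameter. The bound of \cite{B22} is polynomial in the degree, but it also involves heights and the distance to the singular points and to the improper intersections. Finally, Binyamini \cite{B24} proved Khovanskii's conjecture, allowing logarithmic poles along coordinate divisors. His bounds are primitive recursive, and he conjectured that the resulting structure is sharply o-minimal, which would make them polynomial in the degree.

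\subsection{Statement of the results}

\begin{Thm}\label{thm:main}
Let $\vf$ be a finite tuple in a singular Noetherian ring on $U\subset\C^n$, and let $K\subset U$ be compact. There is a constant $C$ such that any $n$ functions of degree $d\ge1$ have at most $(2d)^C$ isolated common zeros in $K$, counted with multiplicities.
\end{Thm}

The set $K$ does not depend on the equations. In particular, the theorem bounds the number of solutions converging to a singular point in any deformation of the equations, however it depends on its parameter.

The core of Theorem~\ref{thm:main} is the following uniform statement. Put $D=\{|x|<2\}$ and $A=\{1<|x|<2\}$.

\begin{Thm}\label{thm:uniform}
Let $\varphi_1,\dots,\varphi_n$ be holomorphic in $D$. Suppose that on $A$ each $\varphi_i$ is a component of a holomorphic solution $g:A\to\C^m$ of a polynomial system $g'=G(x,g)$, where $\deg G$, the moduli of the coefficients of $G$, and $\sup_A|g|$ are at most $R$. Then any $n$ polynomials of degree $d\ge1$ in $x_i$ and $\varphi_i^{(l)}(x_i)$, $l\le R$, have at most $(2d)^{C}$ isolated common zeros in the closed unit polydisc, counted with multiplicities. The constant $C$ depends only on $n,m,R$.
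\end{Thm}

Thus the number, the position and the type of the singular points in the unit disc play no role.

\begin{Rem}
Our exponents are large and we do not try to optimize them. Systems in several variables that are irregular along a hypersurface are covered only when their solutions can be built as in Definition~\ref{def:class}. We do not prove a bound for general such systems or for divergent solutions in sectors, and we do not prove sharp o-minimality.
\end{Rem}

From now on $\poly(d)$ stands for $(2d)^C$, where $C$ does not depend on $d$ or on the functions of degree $d$ under consideration. The letter $C$ denotes constants of the same kind.

\subsection{Applications: {\L}ojasiewicz inequality and rational points}

Fix a tuple $\vf$ in a singular Noetherian ring on $U$. We use Lemma~\ref{lem:volume} below, which turns Theorem~\ref{thm:main} into bounds for volumes and for numbers of irreducible components.

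\begin{Thm}
Let $p\in U\cap\R^n$ and let $F,G$ be functions of degree $d$, real on $\R^n$ near $p$. Suppose that $F(p)=0$ and that $\{F=0\}\subset\{G=0\}$ near $p$ in $\R^n$. Then $|F|\ge|G|^k$ near $p$ in $\R^n$, for some $k\le\poly(d)$.
\end{Thm}

\begin{proof}
We follow the polar curve argument of \cite{G95,BN15}. We may assume $G\not\equiv0$. Take a small closed real ball around $p$, with boundary $\{Q=0\}$, and minimize $|F|$ on the level sets of $|G|$ in it. Curve selection gives an analytic arc $\gamma(s)$ of minimizers with $G\circ\gamma\not\equiv0$ and $G(\gamma(0))=0$. Let $a,b$ be the orders of $F\circ\gamma$ and $G\circ\gamma$ at $0$; both are finite. Any $k>a/b$ will do, so we may assume $a>0$.

The arc lies in the complex analytic set $\Sigma$ given by $dF\wedge dG=0$, or by $Q=dF\wedge dG\wedge dQ=0$ if it runs along the boundary. Let $Z$ be an irreducible component of $\Sigma$ containing it. For generic $c$, each component of $Z\cap\{F=c\}$ is a component of $\Sigma\cap\{F=c\}$, and $G$ is constant on it because $dF\wedge dG$ restricts to zero on $Z$. For small $c\ne0$ the equation $F\circ\gamma=c$ has $a$ complex solutions near $0$, and $G\circ\gamma$ takes at least $a/b$ values at them. So $a/b$ is at most the number of components of $\Sigma\cap\{F=c\}$ meeting a fixed compact neighborhood of $p$, which is at most $\poly(d)$.
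\end{proof}

\begin{Thm}\label{thm:count}
Let $X\subset U$ be the common zero set of functions of degree $d$, and let $K\subset U$ be compact. For $H\ge3$, at most $(2d\log H)^C$ rational points of $X\cap K$ of height at most $H$ lie on no germ of an algebraic curve contained in $X$.
\end{Thm}

We use the following known fact. It combines the construction of Weierstrass polydiscs from a volume bound \cite{B22} with the interpolation determinants of \cite[\S3]{BN17}.

\begin{Fact}\label{fact:interp}
Let $K'\subset U$ be a compact neighborhood of $K$. Let $Y\subset U$ be analytic of pure dimension $j$, where $1\le j<n$, and let $\nu\ge\max(2,\vol(Y\cap K'))$. For any $j+1$ of the coordinates, some nonzero polynomial in them of degree at most $(\nu\log H)^C$ vanishes at all rational points of $Y\cap K$ of height at most $H$. Here $C$ depends only on $K,K'$.
\end{Fact}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
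The induction is that of \cite{B19b}. Let $W\subset\C^n$ be an irreducible algebraic variety of dimension $k\ge1$ and degree at most $(2d\log H)^C$; initially $W=\C^n$. Choose a linear combination $P$ of the equations of $X$ that vanishes identically only on those components of $W\cap U$ which lie in $X$. The points to be counted on $W$ then lie in the union $Y$ of the $(k-1)$-dimensional components of $W\cap\{P=0\}$. As $W$ is cut out by polynomials of degree $\deg W$, we have $\vol(Y\cap K')\le(2d\log H)^C$.

For $k=1$ this bounds the number of points. For $k>1$ apply Fact~\ref{fact:interp} to $k$ coordinates algebraically independent on $W$. Then replace $W$ by the components of its intersection with the resulting hypersurface. The process ends after at most $n$ steps.
\end{proof}

\section{Background}

\subsection{Integration on analytic sets}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $\beta=dd^c|z|^2$ be the Euclidean form and $\omega$ the Fubini--Study form of a projective space. We freely use Stokes' theorem on analytic sets, the formulas of Wirtinger and Crofton, and Lelong's lower bound for the volume of an analytic set passing through the center of a ball \cite{Ch}.

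An analytic subset $X$ of a ball, of pure dimension $k\ge1$, is a stationary integral varifold. It therefore satisfies the Sobolev inequality \cite{All,MS}
\begin{equation}\label{eq:sobolev}
 \|h\|_{L^p(X)}\le C\int_X|\nabla h|,\qquad p=\frac{2k}{2k-1},
\end{equation}
for smooth $h$ with compact support in the ball. The constant does not depend on $X$. Gradients are always taken along the set of integration.

\subsection{The B\'ezout property}

\begin{Def}
A ring $S$ on $U$ has the \emph{B\'ezout property} if the following holds for every finite tuple $\vf$ in $S$, every $s\ge0$ and every compact $K\subset U$. Any $n+s$ polynomials of degree $d$ in $x,\vf(x)$ and $y\in\C^s$ have at most $\poly(d)$ nondegenerate common zeros in $K\times\C^s$.
\end{Def}

The property is local on $U$, and it passes to subrings and to $S[y]$. Dilations of $y$ preserve degrees, so it suffices to count the zeros with $|y|\le1$. Adding small generic constants to the equations preserves any finite set of nondegenerate zeros and moves it off any prescribed proper analytic subset. Such a subset can therefore be ignored in verifying the property.

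\begin{Lem}\label{lem:volume}
Let $S$ have the B\'ezout property, and let $X$ be the common zero set of functions of degree $d$.
\begin{enumerate}
\item $X$ has at most $\poly(d)$ isolated points in $K$. If there are $n$ functions, the points may be counted with multiplicities.
\item The union of the $j$-dimensional components of $X$ has volume at most $\poly(d)$ in $K$.
\item At most $\poly(d)$ irreducible components of $X$ meet $K$.
\end{enumerate}
\end{Lem}

\begin{proof}
Replace the functions by $n$ generic linear combinations and add small generic constants. An isolated zero of multiplicity $\mu$ splits into $\mu$ nondegenerate zeros, which gives (1). By Wirtinger's formula, (2) follows from (1) applied to the generic fibers of the projections to $j$ coordinates. Lelong's bound and (2), for a larger compact set, give (3).
\end{proof}

\begin{Lem}\label{lem:graph}
Let $T$ have the B\'ezout property on a domain in $\C^n_x\times\C^k_t$ containing the graph of a holomorphic map $U\to\C^k$. Suppose that $Q_1,\dots,Q_k\in T$ vanish on the graph and that $\det(\partial Q/\partial t)$ does not vanish identically there. Then the restriction of $T$ to the graph has the B\'ezout property on $U$. In particular, if $S$ has the property then so does $\cO(U)\cap\operatorname{Frac}S$.
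\end{Lem}

\begin{proof}
Outside the zero set of the determinant, a nondegenerate zero of a system on the graph is a nondegenerate zero of the same system with $Q=0$ appended. For the last claim take $T=S[t]$ and $Q_i=b_it_i-a_i$ with $a_i,b_i\in S$.
\end{proof}

\section{Structure of the proof}

\subsection{The two principles}

\begin{Thm}\label{thm:hartogs}
Let $S$ be a ring on $U$ and let $E\subset U$ be compact. If $S$ has the B\'ezout property on $U\setminus E$, then it has it on $U$.
\end{Thm}

\begin{Thm}\label{thm:extension}
Let $S$ be a differential ring on $U$ with the B\'ezout property, and let $g:U\to\C^m$ be a holomorphic solution of~\eqref{eq:log}. Then the differential ring generated by $S$ and $g$ has the B\'ezout property.
\end{Thm}

Theorem~\ref{thm:extension} assumes nothing about $S$ beyond a bound for its \emph{complex} zeros. This is essential for the induction below. A bound for real zeros would involve the complex conjugates of the elements of $S$, and would double the number of singular variables.

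\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $S_n$ be the differential ring on $D^n$ generated by the $\varphi_i(x_i)$. We show by induction on $n$ that it has the B\'ezout property. For $n=0$ this is B\'ezout's theorem.

By induction $S_{n-1}[x_n]$ has the property on $D^{n-1}\times A$. The system for $\varphi_n$ has the form~\eqref{eq:log} with $q_1=x_n$. So $S_n$ has the property on $D^{n-1}\times A$, by Theorem~\ref{thm:extension}. Permuting the variables, it has the property outside the closed unit polydisc, and hence on $D^n$ by Theorem~\ref{thm:hartogs}. Lemma~\ref{lem:volume}(1) accounts for the multiplicities.

The exponents produced in the proofs of Theorems~\ref{thm:hartogs} and~\ref{thm:extension} depend only on the dimensions, the compact sets, the degrees in~\eqref{eq:log}, the constant in~\eqref{eq:ineq}, and the exponents assumed for the given ring. Here the last of these are needed only for derivatives of the $\varphi_i$ up to an order bounded in terms of $n,m,R$. The other data are also bounded in these terms, and the uniformity follows.
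\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a differential ring $S$ on $U$ \emph{stable} if the following holds for all differentially algebraic $\varphi_1,\dots,\varphi_k$ on domains $D_1,\dots,D_k$, where $k\ge0$. The differential ring generated by $S$ and the $\varphi_i(t_i)$ has the B\'ezout property on $U\times\prod D_i$.

First, $\C[x]$ is stable. Given $\varphi$, choose an equation $P(t,\varphi,\dots,\varphi^{(l)})=0$ of minimal order and then of minimal degree in $\varphi^{(l)}$. The function $\sigma=\partial P/\partial\varphi^{(l)}$ has isolated zeros. Away from them $(\varphi,\dots,\varphi^{(l)},1/\sigma)$ solves a polynomial system. Every point is the center of a small closed annulus free of these zeros. After rescaling, the preceding proof gives the B\'ezout property near every point.

Step (N) preserves stability, by Theorem~\ref{thm:extension} applied on $U\times\prod D_i$. For step (C), add $\varphi(t_0)$ to the list $\varphi_1,\dots,\varphi_k$ and restrict to the graph $t_0=h(x)$ using Lemma~\ref{lem:graph}. So every singular Noetherian ring is stable, and Lemma~\ref{lem:volume}(1) finishes the proof.
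\end{proof}

\subsection{An integral expression for the number of zeros}\label{ssec:mass}

Consider a differential ring $S$ with the B\'ezout property on a domain $\Omega\subset\C^N$, and nonzero $q_1,\dots,q_r\in S$ with product $q$. Let $w:\Omega\to\C^m$ be a holomorphic map, whose components need not lie in $S$. Let $\eta$ be a $\C^m$-valued $1$-form with coefficients in $S[1/q]$. We assume that over each compact subset of $\Omega$,
\begin{equation}\label{eq:ineq}
 |dw(\tau)-\eta(\tau)|\le C|w|\sum_{i}\Big|\frac{dq_i(\tau)}{q_i}\Big|
\end{equation}
for all tangent vectors $\tau$ at points where $q\ne0$. For $\e>0$ put
\[
 w_\e=(w,\e):\Omega\to\C^{m+1}\setminus\{0\},\qquad u_\e=\log|w_\e|^2,\qquad\theta_\e=dd^cu_\e.
\]
Thus $\theta_\e$ is the pullback of $\omega$ under $[w_\e]:\Omega\to\PP^m$.

An irreducible analytic set $Y\subset\Omega$ of dimension $j$ is \emph{admissible of degree $d$} if it has a point with $q\ne0$ near which it is cut out by $N-j$ functions of degree $d$ with independent differentials. An \emph{admissible function} on $Y$ is a ratio of two functions of degree $\poly(d)$ whose denominator does not vanish identically on $Y$.

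\begin{Thm}\label{thm:mass}
Fix a finite tuple in $S$ and a compact $K\subset\Omega$. For every admissible $Y$ of dimension $j$ and degree $d$,
\[
 \int_{Y\cap K}\theta_\e^{\,j}\le\poly(d),
\]
with an exponent independent of $Y$ and $\e$.
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
All derivatives of $g$ lie in $\operatorname{Frac}S[g]$, so by Lemma~\ref{lem:graph} it suffices to treat $S[g]$. We absorb the auxiliary variables into $x$. We must then count the nondegenerate zeros of a system $P(x,g(x))=0$ in a compact set, outside $\{q=0\}$. On $\Omega=U\times\C^m$, with the ring $S[y]$, put
\[
 w=y-g(x),\qquad \eta=dy-\sum_iF_i(x,y)\,\frac{dq_i}{q_i}.
\]
Then $dw-\eta=\sum_i(F_i(x,y)-F_i(x,g))\,dq_i/q_i$, which gives~\eqref{eq:ineq}.

For each zero $p$, the point $(p,g(p))$ lies on an admissible $m$-dimensional component $Y$ of $\{P(x,y)=0\}$, and $w|_Y$ is locally biholomorphic there. The measures $(dd^c\log(|z|^2+\e^2))^m$ on $\C^m$ tend to the unit mass at the origin. So each zero contributes at least $1-o(1)$ to the integral of $\theta_\e^m$ as $\e\to0$. At most $\poly(d)$ components are involved, by Lemma~\ref{lem:volume}(3), and Theorem~\ref{thm:mass} applies to each.
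\end{proof}

\subsection{The inductive step}\label{ssec:step}

We prove Theorem~\ref{thm:mass} by induction on $j$, simultaneously for all data as in \S\ref{ssec:mass}. It is trivial for $j=0$, and also for $j>m$ since then $\theta_\e^j=0$. Here and in \S\ref{sec:flux} we fix $1\le j\le m$ and assume the theorem in dimensions less than $j$. We write $u,\theta$ for $u_\e,\theta_\e$. No constant will depend on $\e$.

Let $\G$ be the Grassmannian of linear subspaces $L\subset\C^{m+1}$ of codimension $j-1$, and put
\[
 \Gamma_L=\{z\in Y:w_\e(z)\in L\}.
\]
The set of pairs $(z,L)$ with $z\in\Gamma_L$ is a fiber bundle over $Y$ whose total space has dimension $\dim\G+1$. So for almost every $L$ the set $\Gamma_L$ is empty or a curve, with no component in a prescribed proper analytic subset of $Y$.

We now prove the theorem assuming Propositions~\ref{prop:logder}, \ref{prop:change} and~\ref{prop:rolle} of \S\ref{sec:flux}. The plan is to turn the integral into a boundary term and to compute it on well-chosen curves $\Gamma_L$. On each such curve an inequality of Rolle type eliminates $w$.

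\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Let $\chi\ge0$ be smooth, compactly supported in $\Omega$ and equal to $1$ on $K$. By Stokes' theorem,
\[
 \int_Y\chi\,\theta^j=-\frac i{2\pi}\int_Y\partial\chi\wedge\bar\partial u\wedge\theta^{j-1}.
\]
It therefore suffices to bound
\begin{equation}\label{eq:flux}
 I=\int_Y\psi\,dt\wedge\bar\partial u\wedge\theta^{j-1},
\end{equation}
where $\psi$ is a fixed smooth function with compact support and $t$ is a coordinate. We may assume that $t$ is not constant on $Y$.

Append a zero component to $\eta$, so that~\eqref{eq:ineq} holds for $w_\e$. Enlarge the tuple by its first derivatives, the $q_i$ and the numerators of the coefficients of $\eta$. Cramer's rule gives vector fields $\xi_0,\dots,\xi_{j-1}$ with admissible coefficients that generically form a basis of $TY$, with $\xi_0t=1$ and $\xi_it=0$ for $i>0$. Take a maximal generically independent subset of $\eta(\xi_1),\dots,\eta(\xi_{j-1})$, and complete it by standard basis vectors to $j-1$ generically independent vectors. Their span $E$ is a meromorphic map from $Y$ to the Grassmannian of $(j-1)$-planes in $\C^{m+1}$, and generically $\eta(TY\cap\ker dt)\subset E$.

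Insert into~\eqref{eq:flux} a fixed partition of unity on this Grassmannian, subordinate to the standard charts. Consider a chart meeting the image of $E$. It corresponds to a splitting $\zeta=(\zeta',\zeta'')$ of the coordinates of $\C^{m+1}$, with $\zeta'\in\C^{j-1}$, in which $E=\{\zeta''=B\zeta'\}$. The entries of the matrix $B$ are admissible, and
\begin{equation}\label{eq:normal}
 \eta''-B\eta'=v\,dt\quad\text{on }Y,
\end{equation}
where $v=(\eta''-B\eta')(\xi_0)$ is a vector of admissible functions. Replace $\Omega$ by its product with the space of matrices, and $Y$ by the closure of the graph of $B$. This set is admissible of degree $\poly(d)$. We are left with an integral~\eqref{eq:flux} in which $\psi$ is again fixed and compactly supported, \eqref{eq:normal} holds, and the entries of $B$ are among the coordinates.

Let $K'$ be a compact neighborhood of $\supp\psi$, and let $M\ge1$ bound $\|B\|$ on $K'$. Fix a smooth probability measure $\mu$ on $\G$ supported on the subspaces
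\begin{equation}\label{eq:goodL}
 L=\{\zeta'=\Lambda\zeta''\},\qquad\|\Lambda\|\le\frac1{2M}.
\end{equation}
On the curves $\Gamma_L$, with the Euclidean metric, put
\begin{equation}\label{eq:kappa}
 \kappa=1+\sum_i\Big|\frac{dq_i}{q_i}\Big|+\sum_{v_i\not\equiv0}\Big|\frac{dv_i}{v_i}\Big|.
\end{equation}
Applying Propositions~\ref{prop:change}, \ref{prop:rolle} and~\ref{prop:logder} in this order, we obtain
\begin{align*}
 |I|&\le\poly(d)+\int_\G\int_{\Gamma_L}|\psi\,dt\wedge\bar\partial u|\;d\mu(L)\\
 &\le\poly(d)+C\int_\G\int_{\Gamma_L\cap K'}\kappa\,\beta\;d\mu(L)\le\poly(d).\qedhere
\end{align*}
\end{proof}

\section{Removing the singularities}

\subsection{A gradient estimate}

A bound on the level sets of a meromorphic function $h$ controls the energy of $\log|h|$ in each unit range of its values. We have no bound on the number of ranges that occur, and the following lemma makes one unnecessary. It is a version for analytic sets of an estimate of Boccardo and Gallou\"et \cite{BG}.

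\begin{Lem}\label{lem:gradient}
Let $W$ be a Hermitian manifold, $K\subset W$ compact and $K'$ a compact neighborhood of $K$. Let $X\subset W$ be analytic of pure dimension $k\ge1$. Let $u:W\to[-\infty,\infty]$ be continuous, smooth where it is finite, and finite almost everywhere on $X$. Suppose that for some $\nu\ge2$,
\[
 \vol(X\cap K')\le\nu,\qquad\int_{X\cap K'\cap\{s\le u\le s+1\}}|\nabla u|^2\le\nu\quad\text{for all }s\in\R.
\]
Then $\int_{X\cap K}|\nabla u|\le\nu^C$, where $C$ depends only on $W,K,K'$.
\end{Lem}

\begin{proof}
Using finitely many charts, we may take $K,K'$ to be concentric Euclidean balls of radii $1,2$. Let $X_r$ be the part of $X$ in the ball of radius $r$, and let $p$ be as in~\eqref{eq:sobolev}. Let $\delta>0$ be a small constant. Choose a nonempty set $\Sigma\subset\R$ of at most $1+\nu/\delta$ points such that $\vol(X_2\cap\{u\in J\})\le\delta$ for each component $J$ of $\R\setminus\Sigma$. Put $\Delta=\dist(u,\Sigma)$, and for $\ell\ge1$ put
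\[
 V(r,\ell)=\vol(X_r\cap\{\Delta>\ell\}),\qquad G(r,\ell)=\int_{X_r\cap\{\ell<\Delta\le2\ell\}}|\nabla u|.
\]
The values of $u$ with $\Delta\le2\ell$ are covered by $C\nu\ell$ unit intervals. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
 G(r,\ell)^2\le C\nu^2\ell\,V(r,\ell).
\end{equation}

Let $1\le r<r'\le2$ with $r'-r=1/(2k)$. We claim that
\begin{equation}\label{eq:iso}
 V(r,2\ell)\le C\big(G(r',\ell)/\ell\big)^p.
\end{equation}
By the coarea formula we can choose $\lambda\in(\ell,2\ell)$, outside any null set, so that $X_{r'}\cap\{\Delta=\lambda\}$ has $(2k-1)$-dimensional area at most $G(r',\ell)/\ell$. For a component $J$ of $\{\dist(\cdot,\Sigma)>\lambda\}$, let $P_J$ be the area of $X_{r'}\cap\{u\in\partial J\}$ and let $m(\rho)=\vol(X_\rho\cap\{u\in J\})$. Apply~\eqref{eq:sobolev} to smooth approximations of the indicator of $\{u\in J,\ |z|<\rho\}$. This gives
\[
 m(\rho)^{1/p}\le C\big(P_J+m'(\rho)\big)\qquad\text{for almost all }\rho\in(r,r').
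\]
If $m(r)^{1/p}>2CP_J$, then $m'\ge m^{1/p}/(2C)$ almost everywhere on $(r,r')$. The increasing function $m^{1/(2k)}$ then has derivative at least $1/(4kC)$, which contradicts $m(r')\le\delta$ if $\delta$ is small. So $m(r)\le(2CP_J)^p$. Summing over $J$ proves~\eqref{eq:iso}.

By~\eqref{eq:CS} and~\eqref{eq:iso}, a bound $V(r',\ell)\le\nu^C\ell^{-e}$ for all $\ell\ge1$ implies the same bound for $V(r,\ell)$, with a larger $C$ and with $e$ replaced by $e'=p(1+e)/2$. We have $e'\ge e+1/(2k-1)$ if $e\le1$, and $e'>1$ if $e>1$. Starting from $e=0$ at radius $2$, we reach $e>1$ at radius $1$. Now~\eqref{eq:CS} gives $\sum_{i\ge0}G(1,2^i)\le\nu^C$. The integral over $\{\Delta\le1\}$ is bounded directly by Cauchy--Schwarz.
\end{proof}

We will use the lemma for $u=\log|h|^2$, where $h$ is the coordinate on a factor $\PP^1$ of $W$. In this case
\begin{equation}\label{eq:window}
 i\,\partial u\wedge\bar\partial u\le C\,(e^{-s/2}h)^*\omega\qquad\text{on }\{s\le u\le s+1\}.
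\end{equation}

\subsection{Extension across a compact set}

\begin{proof}[Proof of Theorem~\ref{thm:hartogs}]
We argue by induction on the number $s$ of auxiliary variables. Let $N=n+s$, and consider a finite set $Z\subset K\times\C^s$ of nondegenerate common zeros of functions $P_1,\dots,P_N$ of degree $d$. Let $\chi:U\to[0,1]$ be smooth, compactly supported and equal to $1$ near $K\cup E$. Let $K'\subset U\setminus E$ be a compact neighborhood of $\supp d\chi$.

Homogenize the equations in $y$. Let $\Gamma\subset U\times\PP^s$ be the union of the irreducible components of $\{P_1=\dots=P_{N-1}=0\}$ that meet $Z$. It is a curve. Outside a discrete set it lies in $U\times\C^s$ and $dP_1,\dots,dP_{N-1}$ are independent.

Put $h=P_N$ if $s=0$. Otherwise put $h=P_N/l^d$ for a generic affine function $l(y)$. Then $h$ is meromorphic on $\Gamma$, vanishes on $Z$, and vanishes identically on no component. For $s=0$ it has no poles. For $s>0$ its poles have order at most $d$ and are nondegenerate zeros of $P_1,\dots,P_{N-1},l$. Solving $l=0$ for one variable gives a system with $s-1$ auxiliary variables. By induction, $h$ has at most $\poly(d)$ poles over $\supp\chi$.

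On the normalization of $\Gamma$, Stokes' theorem gives
\[
 \Big|\sum_z\chi(z)\operatorname{ord}_zh\Big|=\frac1{2\pi}\Big|\int_\Gamma d\chi\wedge\frac{dh}h\Big|.
\]
It remains to bound the right-hand side. Let $X\subset(U\setminus E)\times\PP^s\times\PP^1$ be the graph of $h$. Over $K'$, the curve $\Gamma$ meets a generic hypersurface $\{x_i=c\}$, a generic hyperplane of $\PP^s$, and a generic level set $\{h=c\}$ in at most $\poly(d)$ points each. Indeed, these points are nondegenerate zeros in $K'\times\C^s$ of systems of degree $d$. By Crofton's formula and~\eqref{eq:window}, Lemma~\ref{lem:gradient} applies to $X$ and $\log|h|^2$ with $\nu=\poly(d)$. So the right-hand side, and with it $\#Z$, is at most $\poly(d)$.
\end{proof}

\section{Estimating the boundary term}\label{sec:flux}

We keep the notation and the inductive hypothesis of \S\ref{ssec:step}. Throughout, $Y$ is admissible of dimension $j$ and degree $d$, and $\mu$ is a fixed smooth probability measure on $\G$.

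\subsection{Consequences of the inductive hypothesis}

\begin{Lem}\label{lem:slice}
Let $Y'$ be admissible of dimension $k$ and degree $d$, and let $h_1,\dots,h_a$ be admissible functions on it, where $0\le k-a<j$. Then
\[
 \int_{Y'\cap K}h_1^*\omega\wedge\dots\wedge h_a^*\omega\wedge\theta^{k-a}\le\poly(d).
\]
The same holds if some of the factors $h_i^*\omega$ are replaced by $\beta$.
\end{Lem}

\begin{proof}
Discard the proper analytic subset of $Y'$ where $q$ or a denominator vanishes, or where the differentials of the equations are dependent. By Sard's theorem, for almost all $c$ the fiber $\{h=c\}$ is a transversal intersection at each of its points. It is thus dense in a union of admissible sets of dimension $k-a$ and degree $\poly(d)$. At most $\poly(d)$ of them meet $K$, by Lemma~\ref{lem:volume}(3). Apply the inductive hypothesis to each and integrate over $c\in(\PP^1)^a$. The last claim follows from $\beta\le C\sum z_i^*\omega$ on $K$.
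\end{proof}

\begin{Lem}\label{lem:du}
Let $Y'$ be admissible of dimension $j-1\ge1$ and degree $d$. In the metric $\beta+\theta$ we have $\int_{Y'\cap K}|\nabla u|\le\poly(d)$.
\end{Lem}

\begin{proof}
Apply Lemma~\ref{lem:gradient} to the graph of $[w_\e]$ over $Y'$, inside $\Omega\times\PP^m$. Its volume is bounded by Lemma~\ref{lem:slice}. Given $s$, let $\e'^2=\e^2+e^s$. Then $u_{\e'}=\log(e^u+e^s)$ and
\[
 \theta_{\e'}=\frac{e^u}{e^u+e^s}\,\theta+\frac{e^{u+s}}{(e^u+e^s)^2}\,\frac i{2\pi}\,\partial u\wedge\bar\partial u.
\]
On $\{s\le u\le s+1\}$ both coefficients are at least $1/6$. So the energy of $u$ on this set is at most $C\int_{Y'\cap K'}(\beta+\theta_{\e'})^{j-1}$. This is at most $\poly(d)$ by Lemma~\ref{lem:slice}, whose bound is uniform in $\e$.
\end{proof}

The inductive hypothesis controls the curves $\Gamma_L$ only on average. We therefore apply Lemma~\ref{lem:gradient} to their total space, whose volume does not involve the unknown integral of $\theta^j$.

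\begin{Prop}\label{prop:logder}
For every admissible function $h\not\equiv0$ on $Y$,
\[
 \int_\G\int_{\Gamma_L\cap K}\Big(1+\Big|\frac{dh}h\Big|\Big)\beta\;d\mu(L)\le\poly(d).
\]
\end{Prop}

\begin{proof}
Let $b=\dim\G$ and let $\omega_\G$ be an invariant K\"ahler form on $\G$. Let $X\subset\Omega\times\PP^1\times\G$ be the closure of $\{(z,h(z),L):z\in\Gamma_L\}$. It is analytic of pure dimension $b+1$.

Integrate $\omega_\G^{b+1-a}$ along the fibers of $\{(\zeta,L):\zeta\in\PP(L)\}\to\PP^m$. For $1\le a\le j$ the result is a unitarily invariant $(j-a,j-a)$-form, hence a constant multiple of $\omega^{j-a}$. For $a=0$ and for $a>j$ it vanishes by dimension. So, with $\gamma=\beta+h^*\omega$, the volume of $X$ over $K'$ is at most
\[
 C\sum_{a=1}^j\int_{Y\cap K'}\gamma^a\wedge\theta^{j-a}.
\]
By~\eqref{eq:window}, the energy of $\log|h|^2$ in a unit range of its values is bounded by the same sum with one factor $\gamma$ replaced by $(e^{-s/2}h)^*\omega$. Both sums are at most $\poly(d)$ by Lemma~\ref{lem:slice}. Lemma~\ref{lem:gradient} now bounds the integral of $1+|\nabla\log|h|^2|$ over the part of $X$ above $K$.

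Since $\gamma\wedge\omega_\G^b\le(\gamma+\omega_\G)^{b+1}$, Fubini's theorem gives the claim with the metric $\gamma$ in place of $\beta$. On a curve the expression $(1+|dh/h|)\beta$ increases with the metric, so the claim follows.
\end{proof}

\subsection{Choosing the curves}

By Crofton's formula, $\theta^{j-1}$ is the average of the curves $\Gamma_L$ over the invariant measure. Up to an error controlled by induction, any other smooth measure may be used.

\begin{Prop}\label{prop:change}
Let $\alpha$ be a fixed smooth $(1,0)$-form with compact support in $\Omega$. Then
\[
 \Big|\int_Y\alpha\wedge\bar\partial u\wedge\theta^{j-1}-\int_\G\int_{\Gamma_L}\alpha\wedge\bar\partial u\;d\mu(L)\Big|\le\poly(d).
\]
\end{Prop}

\begin{proof}
For $j=1$ the two terms coincide, so let $j\ge2$. The current $\Psi=\int[\PP(L)]\,d\mu(L)$ on $\PP^m$ is a fiber integral of the smooth form $\mu$. It is thus a smooth closed $(j-1,j-1)$-form, cohomologous to $\omega^{j-1}$. By the $dd^c$-lemma, $\Psi=\omega^{j-1}+dd^c\xi$ for a fixed smooth $(j-2,j-2)$-form $\xi$. Pull these forms back by $[w_\e]$. The double integral equals $\int_Y\alpha\wedge\bar\partial u\wedge\Psi$. So, up to sign, the difference to be estimated is
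\[
 \int_Y\alpha\wedge\bar\partial u\wedge dd^c\xi=\int_Y\bar\partial\alpha\wedge\theta\wedge\xi+\int_Ydd^c\alpha\wedge\bar\partial u\wedge\xi.
\]
Let $K=\supp\alpha$. The first term on the right is bounded by $C\int_{Y\cap K}\beta\wedge\theta^{j-1}$, which is at most $\poly(d)$ by Lemma~\ref{lem:slice}.

By polarization, $dz_a\wedge d\bar z_b$ is a linear combination of the forms $dh\wedge d\bar h$ with $h=z_a+i^kz_b$. So the $(2,1)$-form $dd^c\alpha$ is a fixed finite sum of forms $\alpha'\wedge dh\wedge d\bar h$, where $h$ is linear and $\alpha'$ is a smooth $(1,0)$-form supported in $K$. By Fubini's theorem, each summand contributes at most
\[
 C\int_{h(K)}\Big(\int_{Y\cap\{h=c\}}|\alpha'\wedge\bar\partial u\wedge\xi|\Big)\,i\,dc\wedge d\bar c.
\]
As in Lemma~\ref{lem:slice}, for almost every $c$ the inner integral extends over at most $\poly(d)$ admissible sets of dimension $j-1$. The forms $\alpha'$ and $\xi$ are bounded in the metric $\beta+\theta$, uniformly in $\e$. So the inner integral is at most $\poly(d)$ by Lemma~\ref{lem:du}.
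\end{proof}

\subsection{An inequality of Rolle type}

The last proposition is an integrated, vector-valued relative of Voorhoeve's complex Rolle theorem \cite{V} and of its extension by Khovanskii and Yakovenko \cite{KY}. It is the only place where the differential inequality~\eqref{eq:ineq} is used.

\begin{Prop}\label{prop:rolle}
Assume~\eqref{eq:normal}, with $t$ and the entries of $B$ among the coordinates. Let $K'$ be a compact neighborhood of $\supp\psi$ on which $\|B\|\le M$, and let $\kappa$ be given by~\eqref{eq:kappa}. For almost every $L$ as in~\eqref{eq:goodL},
\[
 \int_{\Gamma_L}|\psi\,dt\wedge\bar\partial u|\le C\int_{\Gamma_L\cap K'}\kappa\,\beta.
\]
\end{Prop}

\begin{proof}
For almost every $L$, the identity~\eqref{eq:normal} restricts to $\Gamma_L$, and the $q_i$ and the nonzero $v_i$ restrict to nonzero meromorphic functions on each component. We work on the normalization of $\Gamma_L$, over $K'$. Put
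\[
 \rho=w_\e''-Bw_\e'=(1-B\Lambda)w_\e''.
\]
Since $\|B\Lambda\|\le1/2$ and $|dB|\le C$, we have
\begin{equation}\label{eq:rho}
 C^{-1}|\rho|\le|w_\e|\le C|\rho|,\qquad|dw_\e|\le C(|d\rho|+|\rho|).
\end{equation}
In particular $\rho$ has no zeros. By~\eqref{eq:ineq} and~\eqref{eq:normal},
\begin{equation}\label{eq:drho}
 d\rho=dw_\e''-B\,dw_\e'-dB\,w_\e'=v\,dt+O(\kappa|\rho|).
\end{equation}
Together with~\eqref{eq:rho} and $|dt|\le1$, this gives
\begin{equation}\label{eq:pointwise}
 |dt|\,|\bar\partial u|\le C\Big(\frac{|v|}{|\rho|}\,|dt|^2+\kappa\Big).
\end{equation}
If $v\equiv0$ we are done. Otherwise consider
\[
 \sigma=\frac{\langle\rho,v\rangle}{|\rho|\,|v|},\qquad|\sigma|\le1,
\]
where the Hermitian product is linear in its first argument. We have $|d(v/|v|)|\le C\kappa$ and $\partial|\rho|=\langle d\rho,\rho\rangle/(2|\rho|)$. Hence~\eqref{eq:drho} yields
\begin{equation}\label{eq:dsigma}
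 \partial\sigma=\Big(1-\frac{|\sigma|^2}2\Big)\frac{|v|}{|\rho|}\,dt+O(\kappa).
\end{equation}

Fix a smooth $\psi_1\ge|\psi|$ supported in the interior of $K'$. The form $\psi_1\sigma\,d\bar t$ is bounded and compactly supported. It is smooth outside finitely many zeros and poles of $v$, and in a local coordinate $z$ at such a point its differential is $O(1/|z|)$. So Stokes' theorem applies:
\[
 \int_{\Gamma_L}\psi_1\,\partial\sigma\wedge d\bar t=-\int_{\Gamma_L}\sigma\,\partial\psi_1\wedge d\bar t.
\]
The factor $1-|\sigma|^2/2$ in~\eqref{eq:dsigma} is at least $1/2$, and $i\,dt\wedge d\bar t\ge0$. Therefore
\[
 \int_{\Gamma_L}\psi_1\frac{|v|}{|\rho|}\,|dt|^2\,\beta\le C\int_{\Gamma_L\cap K'}\kappa\,\beta.
\]
With~\eqref{eq:pointwise} this proves the proposition.
\end{proof}

\end{document}
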